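\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}
\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\FF{\mathbb{F}}\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}\def\cX{\mathcal{X}}\def\cA{\mathcal{A}}
\def\fm{\mathfrak{m}}\def\fp{\mathfrak{p}}\def\fa{\mathfrak{a}}\def\fn{\mathfrak{n}}\def\ft{\mathfrak{t}}
\def\ba{\mathbf{a}}\def\bb{\mathbf{b}}\def\bz{\mathbf{z}}
\def\rhob{\bar\rho}
\def\tr{\operatorname{tr}}\def\Sel{\operatorname{Sel}}\def\Spec{\operatorname{Spec}}
\def\ad{\operatorname{Ad}}\def\GL{\mathrm{GL}}
\def\ur{\mathrm{ur}}\def\st{\mathrm{st}}\def\ps{\mathrm{ps}}\def\cu{\mathrm{sc}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

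\begin{document}

\title[Non-optimal levels and types in weight two]{Non-optimal levels and types of the Eisenstein representation for Hilbert modular forms of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real abelian field, $p\geq5$ be a prime unramified in $F$ and $\omega_p$ be the mod $p$ cyclotomic character. We determine all the levels, inertial types and Atkin--Lehner signs of the Hilbert newforms of parallel weight $2$ and trivial character which lift $\omega_p\oplus1$ and are semistable above $p$. Such a form exists exactly when some non-split extension of $\omega_p$ by $1$, compatible with the local data, has a non-zero Selmer class. No assumption is made on class groups or on the primes in the level. As a consequence, every level allowed by the local conditions occurs once it has three prime factors of norm $\pm1$ modulo $p$. For $F=\QQ$ and squarefree level, the result answers the question of Ribet and Yoo on admissible tuples.
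\end{abstract}

\maketitle

\section{Introduction}
Let $p\geq5$ be a prime and $F$ be a totally real field. A Hilbert newform $f$ over $F$, with coefficients in $\overline{\QQ}_p$, has a Galois representation $\rho_f:G_F\to\GL_2(\overline{\QQ}_p)$. We say that $f$ lifts a semi-simple mod $p$ representation $\rhob_0$ if $\rhob_0$ is the semi-simplified reduction of $\rho_f$. Given $\rhob_0$, one would like to know the levels, and more precisely the local types, of all newforms lifting it.

When $F=\QQ$ and $\rhob_0$ is irreducible, Diamond and Taylor \cite{DT} showed that the local conditions found by Carayol \cite{Ca} are essentially the only obstruction. For reducible $\rhob_0$ there are global obstructions too. The case that has been studied longest is $\rhob_0=\omega_p\oplus1$ in weight $2$, which governs rational $p$-torsion on modular abelian varieties. It is also a bad case for deformation theory. Since $H^0(F,\ad^0(\rhob_0)(1))\neq0$, the usual presentation of the deformation ring has one relation too many, and a dimension count produces no lifts.

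In this article we find all the global obstructions in this case.

\subsection{History}
Mazur \cite{M} settled prime level over $\QQ$. Ribet asked for which squarefree $N$, and which signs $a_\ell(f)=\pm1$ at the primes $\ell\mid N$, a newform lifting $\omega_p\oplus1$ exists. His results and those of Yoo are in \cite{Y}. Suppose $N$ has $t$ prime factors and $s$ of the signs are $+1$. They settle $t\leq2$, the case $s=1$, the case of odd $s\geq t-1$, and several families with $t$ even. Yoo treats further cases under a conjecture on Shimura curves. For $t\geq3$ and even $s\geq t-1$, he obtains at most sufficient conditions. Wake and Wang-Erickson \cite{WWE} study squarefree levels through pseudo-deformation rings.

Less is known for other levels and fields. Lang and Wake \cite{LW} found newforms of level $\ell^2$ when $\ell\equiv-1\pmod p$. Lang, Pollack and Wake \cite{LPW} express the number of Eisenstein newforms of level $N\ell^2$ through the number of Eisenstein forms of level $N\ell$, which is not known in general. For Hilbert modular forms, sufficient conditions for Eisenstein congruences are due to Martin \cite{Ma} and to Fretwell and Roberts \cite{FR}.

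Our starting point is the paper \cite{D} of Deo. He raises the level of reducible representations by combining presentations of deformation rings with the theorems of Skinner--Wiles \cite{SW} and Pan \cite{P}, and so proves cases of a conjecture of Billerey and Menares \cite{BM}. He needs weight greater than $2$, a cyclic Selmer group, and a level with no prime factor $\equiv1\pmod p$. We use the same two automorphic theorems, but work in weight $2$ and without the other two hypotheses.

\subsection{Set-up and Main results}
\begin{setup}\label{setup}
Let $F$ be totally real of degree $d$, let $p\geq5$ be unramified in $F$, and put $k=\overline{\FF}_p$ and $\rhob_0=\omega_p\oplus1$. For a finite place $v$, let $q_v$ be its norm and $\phi_v\in G_{F_v}$ be a lift of arithmetic Frobenius. If $v\nmid p$, let $\sigma_v$ be an element of inertia generating its maximal pro-$p$ quotient.

A \emph{type} $\tau$ assigns to each finite place $v$ one of the symbols below, with $\tau_v=\ur$ for almost all $v$. Next to each symbol is the condition it imposes on a newform $f$ with local components $\pi_v$.
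\begin{enumerate}
\item $\ur$: $\pi_v$ is unramified.
\item $\st^+$: $\pi_v$ is the Steinberg representation.
\item $\st^-$, allowed if $q_v\equiv-1\pmod p$: $\pi_v$ is its unramified quadratic twist.
\item $\ps$, allowed if $q_v\equiv1\pmod p$, and $\cu$, allowed if $q_v\equiv-1\pmod p$: $\rho_f(\sigma_v)$ has eigenvalues $\zeta_v^{\pm1}$. Here $\zeta_v\neq1$ is a root of unity of $p$-power order dividing $q_v^2-1$, given as part of $\tau$.
\end{enumerate}
We say that $\tau$ \emph{occurs} if some cuspidal newform of parallel weight $2$, trivial character and type $\tau$ lifts $\rhob_0$.
\end{setup}

The symbols $\ps$ and $\cu$ correspond to principal series and supercuspidal representations of conductor $v^2$. By local-global compatibility, every such newform lifting $\rhob_0$ has a type, provided its level is not divisible by $v^2$ for any $v\mid p$. Put
\begin{align*}
W&=\{v:\tau_v\neq\ur,\ q_v\equiv1\},& U&=W\cup\{v:\tau_v=\st^-\text{ or }\cu\},\\
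T&=\{v\notin W:\tau_v=\st^+\text{ or }\cu\},& \Delta_\tau&=d-1+|T|-|\{v\in W:\tau_v=\st^+\}|.
\end{align*}
The root number of a newform of type $\tau$ is $+1$ exactly when $\Delta_\tau$ is odd.

Let $C_\tau\subset H^1(F,k(-1))$ be the space of classes which are trivial at all $v\mid p$ and unramified outside $U$. For $0\neq c\in C_\tau$, let $V_c$ be $k^2$ with the action
\[g\mapsto\mat{\omega_p(g)}{0}{\omega_p(g)c(g)}{1}.\]
It is a non-split extension of $k(1)$ by $k$. Let $\Sel_\tau(c)\subset H^1(F,V_c)$ be the set of classes of cocycles $\kappa=(\kappa_1,\kappa_2)$ satisfying the following conditions.
\begin{enumerate}
\item[(S1)] Let $v\mid p$, so that $V_c=k(1)\oplus k$ over $F_v$. If $\tau_v=\ur$, the first component of $\kappa$ lies in $\cO_{F_v}^\times\otimes k$ and the second is unramified. If $\tau_v=\st^+$, the second component is zero.
\item[(S2)] If $v\nmid p$ and $\tau_v=\ur$, then $\kappa$ is unramified at $v$.
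\item[(S3)] If $v\nmid p$ and $v\in T$, then $\kappa$ is trivial on the closed subgroup generated by $\phi_v$.
\item[(S4)] If $\tau_v=\st^-$, or if $v\in W$, $\tau_v=\st^+$ and $c|_{G_{F_v}}\neq0$, then $\kappa_1$ is trivial in $H^1(F_v,k(1))$.
\item[(S5)] At the remaining $v\in W$, the functions $c$, $\kappa_1$ and $\kappa_2-\frac12c\kappa_1$ on $G_{F_v}$ span a space of dimension at most $1$.
\end{enumerate}
This set is a cone. It is a subspace if $c|_{G_{F_w}}\neq0$ for all $w\in W$.

\begin{thm}\label{thma}
Keep Set-up~\ref{setup}. If $\tau$ occurs, then $\Sel_\tau(c)\neq\{0\}$ for some non-zero $c\in C_\tau$. If $F$ is abelian over $\QQ$, the converse holds.
\end{thm}

This criterion can be decided almost entirely by counting.

\begin{thm}\label{thmb}
Keep Set-up~\ref{setup} and let $F$ be abelian over $\QQ$. Then $\tau$ occurs if and only if none of the following holds:
\begin{enumerate}
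\item $C_\tau=0$.
\item $C_\tau=kc$ has dimension $1$, $\Delta_\tau$ is even and non-negative, and $\Sel_\tau(c)=0$.
\item $\dim C_\tau\geq2$, $\Delta_\tau=0$, no place has type $\ps$, the map $C_\tau\to H^1(F_w,k(-1))$ is injective for every $w\in W$, and $F$ has no cyclic extension of degree $p$ which is unramified outside $W$ and split at $T$.
\end{enumerate}
In case (3), either $F=\QQ$ and $T=W=\emptyset$, or $\dim C_\tau=2$ and $d\leq3$.
\end{thm}

Call an ideal $\fn$ \emph{allowed} if it is cube-free and $q_v\equiv\pm1\pmod p$ whenever $v^2\mid\fn$. These are the levels of the types. Let $t(\fn)$ be the number of $v\mid\fn$ with $q_v\equiv\pm1\pmod p$. We say that $\fn$ occurs if some type of level $\fn$ does.

\begin{cor}\label{cora}
Let $F$ be abelian and $\fn$ be allowed. If $t(\fn)\geq3$, or if $t(\fn)=2$ and $d\geq4$, then $\fn$ occurs.
\end{cor}

For $F=\QQ$ and a prime $\ell\equiv\pm1\pmod p$, let $c_\ell\in H^1(\QQ,\FF_p(-1))$ be a non-zero class which is trivial at $p$ and unramified outside $\ell$. It is unique up to scalars (see \S\ref{secC}). For a prime $w\equiv1\pmod p$, fix a surjection $\log_w:\FF_w^\times\to\FF_p$.

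\begin{cor}\label{corb}
Let $F=\QQ$ and $N$ be allowed, with $t(N)\geq2$. Then $N$ occurs except in exactly the following cases, in which $w,w_1,w_2\equiv1$, $q\equiv-1$ and $\ell_1,\ell_2\not\equiv\pm1\pmod p$ are primes:
\begin{enumerate}
\item $N=wq^2$, $\log_wq\neq0$, and $c_q$ is non-trivial at $w$.
\item $N=w_1w_2\ell_1\ell_2$, $\det(\log_{w_i}\ell_j)\neq0$, $c_{w_1}$ is non-trivial at $w_2$, and $c_{w_2}$ is non-trivial at $w_1$.
\end{enumerate}
\end{cor}

\begin{cor}\label{corc}
Let $F=\QQ$ and $\tau$ be a type of squarefree level. Suppose $s$ primes have sign $+1$, that $m$ of these are $\equiv1\pmod p$, and that $r$ primes have sign $-1$. Then $\tau$ occurs if and only if $s\geq1$, $m+r\geq1$, and neither of the following holds:
\begin{enumerate}
\item $s$ is even, $U=\{\ell\}$ is a single prime, and $\Sel_\tau(c_\ell)=0$.
\item $(s,m,r)=(2,1,1)$ or $(4,2,0)$, the matrix $(\log_w\ell)_{w\in W,\ell\in T}$ is invertible, and $c_\ell$ is non-trivial at $w$ for all distinct $\ell\in U$ and $w\in W$.
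\end{enumerate}
\end{cor}

\begin{rem}
The exceptions do arise. For $p=5$ the levels $11$, $11\cdot19$ and $19^2$ occur, but $11\cdot19^2$ does not. Indeed, $19$ is not a fifth power modulo $11$. The curve $y^2-xy-2y=x^3-2x^2$ has discriminant $-2^5\cdot19$ and a rational point of order $5$, so its $5$-torsion realizes $c_{19}$. It has fewer than $25$ points over $\FF_{11}$, so $c_{19}$ is non-trivial at $11$.
\end{rem}

\begin{rem}
We use that $F$ is abelian only to quote Theorem~\ref{swp}. Our results hold for every totally real field for which that theorem holds. The recent modularity theorem of Dotto and Thorne \cite{DoT} for general $F$ excludes our $\rhob_0$. We do not treat higher weights, or levels divisible by $v^2$ with $v\mid p$.
\end{rem}

\subsection{The dimension of $C_\tau$}\label{secC}
The Greenberg--Wiles formula \cite[8.7.9]{NSW} gives $\dim C_\tau=|U|+\dim C_\tau^*$, where $C_\tau^*\subset H^1(F,k(2))$ consists of the classes unramified outside $p$ and trivial at $U$. So $\dim C_\tau\geq|U|$. If $U=\emptyset$, the Euler characteristic formula and \cite{Ta} show that $\dim C^*_\tau$ is the $p$-rank of $K_2(\cO_F)$. By the odd part of the Birch--Tate conjecture \cite{Wi}, it follows that
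\[C_\tau=0\iff U=\emptyset\text{ and }p\nmid\zeta_F(-1).\]
For $F=\QQ$ we always have $C_\tau^*=0$. Then $c_\ell$ is ramified at $\ell$, and $\{c_\ell\}_{\ell\in U}$ is a basis of $C_\tau$.

\subsection{Sketch of the proofs of the main results}
We deform the split representation $\rhob_0$, keeping track of the grading by the diagonal torus, as in \cite{BC,WE}. If $\tau$ does not occur, the space of lifts of type $\tau$ is the union of an upper and a lower triangular locus, which meet only in the closed point. We would like to contradict Grothendieck's connectedness theorem, which Skinner and Wiles \cite{SW} applied to deformation rings for another purpose. But there is one equation too many.

We first enlarge the set of ramified places until all relations are local, following B\"ockle \cite{Bo}. The reciprocity law then gives a relation among these relations. We read it as saying that the local coordinates of the universal lift form a vector in a varying Lagrangian subspace $L$ of a quadratic space. The type asks that this vector lie in a second Lagrangian $K$. On the locus where $L\cap K\neq0$ one equation can be saved, and so this locus is connected away from the closed point. It contains the non-split upper triangular lifts. It contains $V_c$ exactly when $\Sel_\tau(c)\neq\{0\}$.

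Selmer groups were described as intersections of Lagrangians by Poonen and Rains \cite{PR}. The saving of one equation is modelled on the ideals of Huneke and Ulrich \cite{HU}, and resembles the cosection localization of Kiem and Li \cite{KL}.

\subsection{Organization of the paper}
Section~\ref{secstr} contains the deformation theory, and is valid for every totally real $F$ in which $p$ is unramified. Theorems~\ref{thma} and \ref{thmb} are proved in \S\ref{secA} and \S\ref{secB}, and the corollaries in \S\ref{seccor}.

\subsection{Notations and Conventions}
Congruences for $q_v$ are modulo $p$, and $\chi_p$ is the $p$-adic cyclotomic character. Let $\cO\subset\overline{\ZZ}_p$ be generated over $\ZZ_p$ by the $\zeta_v$. Its residue field is $\FF_p$. The entries of a representation $\rho$ are written $\rho_{ij}$.

Suppose the variables of a power series ring $P$ over $\cO$ have integer weights. Then $P_j$ denotes the closed span of the monomials of weight $j$. Each element is the convergent sum of its homogeneous components. A \emph{graded ring} is a quotient of such a $P$ by homogeneous elements. A $2\times2$ matrix is \emph{graded} if its diagonal entries have weight $0$, its upper right entry has weight $1$ and its lower left entry has weight $-1$. Products, inverses and limits of graded matrices are graded.

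\section{Structure of deformation rings}\label{secstr}

\subsection{Deformation rings and ordinary deformations}
By the Chebotarev density theorem, we can choose a finite set $\Sigma$ of finite places, containing those above $p$ and those with $\tau_v\neq\ur$, with the following property. For $j=0,1,2$, a class in $H^1(F,\FF_p(j))$ which is unramified outside $p$ and trivial at every $v\in\Sigma$ prime to $p$ is zero. Put $G=G_{F,\Sigma}$. Since $\ad^0(\rhob_0)=\FF_p(1)\oplus\FF_p\oplus\FF_p(-1)$, Poitou--Tate duality gives
\begin{equation}\label{PT}
H^2(G,\ad^0\rhob_0)\hookrightarrow\bigoplus_{v\in\Sigma}H^2(F_v,\ad^0\rhob_0),\qquad
H^1(G,\ad^0\rhob_0)\twoheadrightarrow\bigoplus_{v\mid p}H^1(F_v,\ad^0\rhob_0).
\end{equation}
Let $n_\pm$ be the number of $v\in\Sigma$ with $q_v\equiv\pm1$, and put
\[h=|\Sigma|+n_+,\qquad n=d-1+|\Sigma|.\]

Fix a complex conjugation $g_0$. For $v\in\Sigma$ with $q_v\not\equiv1$, fix $g_v\in G_{F_v}$ with $\omega_p(g_v)\neq1$, taking $g_v=\phi_v$ if $v\nmid p$. Let $\rho$ be a lift of $\rhob_0$ to a complete Noetherian local $\cO$-algebra with finite residue field. By Hensel's lemma, there is a unique matrix $E_v\equiv1$ with diagonal entries $1$ such that $E_v^{-1}\rho(g_v)E_v$ is diagonal. It is graded if $\rho$ is. Put $E_v=1$ if $q_v\equiv1$, and in all cases put $\rho_v=E_v^{-1}\rho|_{G_{F_v}}E_v$. We call $\rho$ \emph{ordinary} if, for each $v\mid p$, $\rho_v$ is upper triangular and its lower right entry is unramified.

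Let $\rho:G\to\GL_2(R)$ be the universal ordinary lift with $\det\rho=\chi_p$ and $\rho(g_0)$ diagonal. All lifts factor through one topologically finitely generated quotient of $G$. So $R$ is generated by the entries of finitely many matrices, and the conditions imposed on them are homogeneous. Hence $R$ is a graded ring and each $\rho(g)$ is a graded matrix.

The mod $p$ tangent space of $R$ is $\ft_1\oplus\ft_0\oplus\ft_{-1}$. Here $\ft_1=H^1(G,\FF_p(1))$, the space $\ft_0$ consists of the classes in $H^1(G,\FF_p)$ unramified above $p$, and $\ft_{-1}$ consists of the classes in $H^1(G,\FF_p(-1))$ trivial above $p$. The three dual Selmer groups vanish by the choice of $\Sigma$. The Greenberg--Wiles formula therefore gives
\begin{equation}\label{tangent}
\dim\ft_1=n,\qquad\dim\ft_0=h-n,\qquad\dim\ft_{-1}=n_++n_-.
\end{equation}

\subsection{Local coordinates}\label{seclocal}
For each $v\in\Sigma$ we now define some homogeneous elements of the maximal ideal of $R$, and equations which they satisfy.

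\emph{Places above $p$.} Let $\Psi$ be the unramified character with $\Psi(\phi_v)=1+e\in\cO\llbracket e\rrbracket$. The cohomology of $G_{F_v}$ with coefficients in $\cO\llbracket e\rrbracket(\chi_p\Psi^{-2})$ is computed by a perfect complex. The groups $H^i(F_v,\FF_p(1))$ have dimensions $0$, $d_v+1$, $1$, where $d_v=[F_v:\QQ_p]$. By duality, the $H^2$ of this complex is $\cO\llbracket e\rrbracket/(e)$. So in suitable bases the complex is
\[\cO\llbracket e\rrbracket^{d_v+1}\to\cO\llbracket e\rrbracket,\qquad(y_0,\dots,y_{d_v})\mapsto ey_0,\]
in degrees $1$ and $2$. Its tensor product with a profinite $\cO\llbracket e\rrbracket$-module $N$ computes $H^*(F_v,N(\chi_p\Psi^{-2}))$. If $eN=0$, then $y_0$ is the connecting map attached to $N[e]/(e^2)$, which is a cup product with an unramified character. In that case $y_0$ is a unit multiple of the valuation on $H^1(F_v,N(1))=F_v^\times\widehat\otimes N$.

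Write $\psi_v=1+e_v$ for the lower right entry of $\rho_v(\phi_v)$. The extension $\rho_v$ has a class in $H^1(F_v,R_1(\chi_p\Psi^{-2}))$, with $e$ acting as $e_v$. Let $b_v\in R_1$ be its coordinate $y_0$. Then $e_vb_v=0$.

\emph{Places prime to $p$.} Inertia has pro-$p$ image. So $\rho_v$ is determined by
\[\Phi_v=\rho_v(\phi_v),\qquad\rho_v(\sigma_v)=\sqrt{1-\det X_v}+X_v,\qquad X_v=\mat{a_v}{b_v}{c_v}{-a_v}.\]
The traceless part of $\rho_v(\sigma_v)^{q_v}$ is $\tilde q_vX_v$, where
\begin{equation}\label{qtilde}
\tilde q_v=q_v-\tfrac16q_v(q_v^2-1)\det X_v+\cdots\in\ZZ_p\llbracket\det X_v\rrbracket.
\end{equation}
The tame relation reads $\Phi_vX_v\Phi_v^{-1}=\tilde q_vX_v$.

If $q_v\not\equiv1$, write $\Phi_v=\mathrm{diag}(q_v\psi_v^{-1},\psi_v)$ and put $e_v=\psi_v^2\tilde q_v-q_v$. The relation gives $a_v=0$ and $e_vb_v=0$. It also gives $c_v=0$ if $q_v\not\equiv-1$. If $q_v\equiv-1$ it gives $e_v'c_v=0$, where $e'_v=\psi_v^2-q_v\tilde q_v$.

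If $q_v\equiv1$, put
\[\mu_v=\frac{\tr\Phi_v}{1+\tilde q_v},\qquad M_v=\Phi_v-\mu_v=\mat{\alpha_v}{\beta_v}{\gamma_v}{\delta_v}.\]
Using $\det\Phi_v=q_v$ and $\Phi_vX_v+X_v\Phi_v=\tr(\Phi_v)X_v+\tr(X_v\Phi_v)$, we get the identities
\begin{gather}
\tr M_v=(\tilde q_v-1)\mu_v,\qquad\tilde q_v\mu_v^2+\det M_v=q_v,\label{Mid}\\
\tilde q_vX_v\Phi_v-\Phi_vX_v=(1+\tilde q_v)X_vM_v-\tr(X_vM_v).\label{Mrel}
\end{gather}

Now set
\[
\begin{array}{llll}
\bz_v=(e_v,b_v),&\ba_v=e_v,&\bb_v=b_v&\text{if }q_v\not\equiv1,\\
\bz_v=(X_v,M_v),&\ba_v=(\delta_v,a_v),&\bb_v=(b_v,\beta_v)&\text{if }q_v\equiv1.
\end{array}
\]
In the second case $\ba_v\cdot\bb_v$ is the upper right entry of $X_vM_v$. Let $\bz$, $\ba$, $\bb$ be the tuples formed over all $v\in\Sigma$. Thus $\ba$ and $\bb$ are vectors of length $h$, with entries of weights $0$ and $1$ respectively.

For $v\nmid p$, the linear part of $\bb_v$ vanishes on a class in $\ft_1$ only if that class is trivial at $v$. The same holds for $\ba_v$ and $\ft_0$. By the choice of $\Sigma$,
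\begin{equation}\label{inj}
\text{the linear part of $\bb$ is injective on $\ft_1$, and that of $\ba$ is injective on $\ft_0$.}
\end{equation}

\subsection{A relation among the relations}
Choose a graded surjection $P\to R$ from a power series ring over $\cO$ whose numbers of variables of weights $1,0,-1$ are given by \eqref{tangent}. Let $I$ be its kernel and $\fm$ the maximal ideal of $P$. By \eqref{inj}, we may assume that the variables $x=(x_1,\dots,x_n)$ of weight $1$ map to $n$ of the entries of $\bb$.

Lift $e_v,b_v$ (for $v\mid p$) and $\Phi_v,X_v$ (for $v\nmid p$) to $P$. We do this preserving weights, the conditions $\det\Phi_v=q_v$ and $\tr X_v=0$, and the zero entries found above, and we use $x$ as the lift of those $n$ entries. Define the other quantities of \S\ref{seclocal} in $P$ by the same formulas. The \emph{local equations} are the following elements of $I$:
\[e_vb_v\ \ (q_v\not\equiv1),\qquad e_v'c_v\ \ (q_v\equiv-1),\qquad\text{the entries of \eqref{Mrel}}\ \ (q_v\equiv1).\]
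Up to units of weight $0$, those of weight $1$ are the $\ba_v\cdot\bb_v$.

\begin{prop}\label{present}
\begin{enumerate}
\item The local equations generate $I$.
\item There are $u_v\in\cO^\times$ such that $\sum_{v\in\Sigma}u_v\,\ba_v\cdot\bb_v\in\fm I$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $I'$ be generated by $\fm I$ and the local equations. Each $\rho_v$ lifts to $P/I'$ with determinant $\chi_p$, and the lift can be taken ordinary if $v\mid p$. By the injection in \eqref{PT}, $\rho$ lifts to $P/I'$. By the surjection in \eqref{PT}, we can modify this lift by a cocycle so that it is conjugate to the chosen local lifts above $p$. It is then ordinary. After conjugating to make the image of $g_0$ diagonal, we obtain a section of $P/I'\to R$. The section is surjective, because the two rings have the same tangent space. So $I'=I$, and Nakayama's lemma applies.

(2) Let $o\in H^2(G,\FF_p(1))\otimes I/\fm I$ be the upper right component of the obstruction to lifting $\rho$ to $P/\fm I$. For $v\nmid p$, the group $H^2(F_v,\ad^0\rhob_0)$ is the cokernel of $\phi_v-q_v$, and the local obstruction is the class of the error $\Phi_vX_v\Phi_v^{-1}-\tilde q_vX_v$ in the tame relation. For $v\mid p$, the local obstruction is the image of the extension class under the connecting map, which is $e_vb_v$. In every case $\mathrm{inv}_v(o)$ is a multiple of $\ba_v\cdot\bb_v$ by an element of $\FF_p^\times$. The sum of the local invariants is zero.
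\end{proof}

Express the sum in (2) as a combination of local equations with coefficients in $\fm$, and take its component of weight $1$. Every element of positive weight lies in the ideal $(x)$. So we get an identity
\[\sum_v u'_v\,\ba_v\cdot\bb_v=\sum_ix_i\nu_i,\qquad u'_v\in P_0^\times,\]
in which each $\nu_i$ has weight $0$ and lies in the ideal generated by the local equations of weight $\leq0$.

\emph{From now on we replace $e_v$ and $M_v$ by $u_v'e_v$ and $u'_vM_v$ in the definitions of $\bz$, $\ba$ and $\bb$.} This multiplies the local equations by units. The local conditions used below are insensitive to such a scaling, so we may ignore it when checking them. The identity becomes $\ba\cdot\bb=x\cdot\nu$.

Order the entries so that $\bb=(x,\bb'')$, and correspondingly $\ba=(\ba',\ba'')$. Write $\bb''=\lambda x$, where $\lambda$ is a matrix over $P_0$, and put $\Lambda=\binom{1}{\lambda}$. Then $x\cdot(\Lambda^t\ba-\nu)=0$. Since $x$ is a regular sequence, there is an alternating matrix $A$ with
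\begin{equation}\label{key}
\bb=\Lambda x,\qquad\Lambda^t\ba=Ax+\nu.
\end{equation}
Taking homogeneous components, we may assume that $A$ has entries in $P_{-1}$. In the coordinates $\xi=(x,\ba'')$ and $\eta=(\ba',\bb'')$, this says
\begin{equation}\label{key2}
\eta=\cA\xi+(\nu,0),\qquad\cA=\mat{A}{-\lambda^t}{\lambda}{0}.
\end{equation}
Let $H$ be the affine space of dimension $2h$ with coordinates $(\ba,\bb)$ and quadratic form $\ba\cdot\bb=\xi\cdot\eta$. An alternating $h\times h$ matrix $\mathcal B$ defines a Lagrangian subspace $L_{\mathcal B}=\{\eta=\mathcal B\xi\}$ of $H$. By \eqref{key2}, we have $(\ba,\bb)\in L_\cA$ over $R$.

\subsection{Imposing the type}\label{sectype}
Let $u=(u_w)\in(\PP^1)^W$, and view each $u_w$ as a line in the plane. We define linear subspaces $Z_u=\prod Z_{v,u}$ of the space with coordinates $\bz$, and $K_u=\prod K_{v,u}$ of $H$, by the following table.
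\[
\begin{array}{l|l|l}
v&Z_{v,u}&K_{v,u}\\\hline
q_v\not\equiv1,\ v\notin T&b=0&b=0\\
v\in T&e=0&e=0\\
q_v\equiv1,\ \ur&X=0&a=b=0\\
q_v\equiv1,\ \st^+&\text{all columns of $X$ and $M$ lie in }u_v&(b,-a),(\beta,\delta)\in u_v\\
q_v\equiv1,\ \ps&\tr M=0;\ (a,\alpha),(b,\beta),(c,\gamma)\in u_v&(a,-\delta),(b,\beta)\in u_v
\end{array}
\]
Each $K_u$ is Lagrangian, and the projection $\varphi:\bz\mapsto(\ba,\bb)$ maps $Z_u$ into $K_u$. The last two rows give the two rulings of the quadric $b\delta+a\beta=0$. So for $w\in W$, each non-zero point of this quadric lies in $K_{w,u}$ for exactly one $u_w$.

At some places we impose one more equation $r_v\in\fm$:
\[
r_v=\begin{cases}
c_v&\text{if $q_v\equiv-1$ and $\tau_v=\ur$ or $\st^+$},\\
e_v'&\text{if }\tau_v=\st^-,\\
\det X_v+\frac14(\zeta_v-\zeta_v^{-1})^2&\text{if $\tau_v=\ps$ or $\cu$}.
\end{cases}
\]
Let $\cX\subset\Spec P$ be the closed set of points at which all $r_v$ vanish and $\bz\in Z_u$ for some $u$. We record how the local equations behave there.
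\begin{enumerate}
\item[(E1)] If $q_v\equiv-1$ and $\tau_v\neq\cu$, then $e'_vc_v\in(r_v)$. If $\tau_v=\cu$, then modulo $r_v$ we have $\tilde q_v=-1$, so $e_v'$ is a unit multiple of $e_v$.
\item[(E2)] If $q_v\equiv1$ and $\tau_v\neq\ps$, then $XM=0$ on $Z_{v,u}$. If $\tau_v=\ps$, then $2XM=\tr(XM)$ on $Z_{v,u}$, and modulo $r_v$ we have $\tilde q_v=1$ and $\tr M_v=0$.
\end{enumerate}
By Proposition~\ref{present}, it follows that $\cX\subset\Spec R$. Define
\[\cX^*=\{\fp\in\cX:\text{ at $\fp$ there is a $u$ with $\bz\in Z_u$ and }L_\cA\cap K_u\neq0\}.\]
Here $u$ is taken over an algebraic closure of the residue field of $\fp$. The set $\cX^*$ is closed, because $(\PP^1)^W$ is proper. The entries $\rho_{12}(g)$ lie in the ideal $(x)$, and $(\ba,\bb)\in L_\cA\cap K_u$ on $\cX$. Therefore
\begin{equation}\label{upper}
\text{every point of $\cX$ at which $\rho_{12}\neq0$ lies in $\cX^*$.}
\end{equation}

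\subsection{Relationship between $\cX^*$ and $\Sel_\tau(c)$}
Let $0\neq c\in C_\tau$, represented by the cocycle with $c(g_0)=0$. The representation $V_{tc}$ over $k\llbracket t\rrbracket$ is an ordinary lift of $\rhob_0$, defined over a finite residue field. It gives a map $P\to k\llbracket t\rrbracket$, whose kernel we call $\fp_c$. This map kills the variables of weights $0$ and $1$. It sends each variable of weight $-1$ to $t$ times a linear function of $c$. In particular it kills all non-units of weight $\geq0$, and the definitions show that $\fp_c\in\cX$.

For homogeneous $y\in P$, let $y(c)\in k$ be the value of its image at $t=1$. With $\bar\Lambda=\Lambda\bmod\fm$, put
\[L(c)=L_{\cA(c)}=\{(\ba,\bar\Lambda x):\bar\Lambda^t\ba=A(c)x\}\subset H(k).\]
The alternating matrix $A(c)$ depends linearly on $c$.

\begin{prop}\label{selmer}
There is a bijection, compatible with scalars, between $\Sel_\tau(c)$ and the union of the spaces $L(c)\cap K_u$ over all $u$ with $\bz(c)\in Z_u$. Under it, the classes coming from $H^1(F,k)$ correspond to the vectors with $\bb=0$. In particular, $\fp_c\in\cX^*$ if and only if $\Sel_\tau(c)\neq\{0\}$.
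\end{prop}
\begin{proof}
Let $\Theta=(\ft_0\oplus\ft_1)\otimes k$. An element $\theta\in\Theta$ assigns values in $k\varepsilon$, where $\varepsilon^2=0$, to the variables of weights $0$ and $1$. Give each variable $y$ of weight $-1$ the value $y(c)$. Only finitely many monomials of a given weight survive. So we get a multiplicative map $y\mapsto y(c)+\varepsilon\dot y$ on the homogeneous elements of $P$. If $y$ has weight $1$, or if $y$ has weight $0$ and $\dot x=0$, then $\dot y$ is the linear part of $y$ evaluated at $\theta$. By \eqref{inj}, the linear map $j(\theta)=(\dot\ba,\dot\bb)$ is injective.

\emph{Step 1: comparison with $L(c)$.} All homogeneous elements of $I$, and all non-units of weight $\geq0$, map into $k\varepsilon$. Looking at the local equations, we see that $I_1$ maps to zero. We also see that $I_0$ maps to zero if and only if
\begin{equation}\label{cup}
c_v(c)\dot\beta_v=\gamma_v(c)\dot b_v\quad\text{whenever }q_v\equiv1.
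\end{equation}
Let $\Theta'\subset\Theta$ be defined by \eqref{cup}. This condition depends only on $\dot\bb$. By the table, it holds if $\dot\bb$ is the $\bb$-component of a vector in $K_u$, where $\bz(c)\in Z_u$.

Since $\nu_i\in I_0$, \eqref{key} gives $j(\Theta')\subset L(c)$. In particular $j(\ft_0\otimes k)=L(c)\cap\{\bb=0\}$, as both sides have dimension $h-n$. Now let $y\in L(c)\cap K_u$ with $\bz(c)\in Z_u$. Choose $\theta$ so that $j(\theta)$ and $y$ have the same $\bb$-component. Then $\theta\in\Theta'$ and $y-j(\theta)\in j(\ft_0\otimes k)$. Hence $L(c)\cap K_u=j(\Theta')\cap K_u$.

\emph{Step 2: comparison with cohomology.} For $\theta\in\Theta'$, the map $y\mapsto\dot y$ is defined on $R_0$ and $R_1$. Apply it to the second column of the identity $\rho(gg')=\rho(g)\rho(g')$. This shows that $\kappa_\theta=(\dot\rho_{12},\dot\rho_{22})$ is a cocycle with values in $V_c$, vanishing at $g_0$. Each class in $H^1(G,V_c)$ has exactly one representative vanishing at $g_0$. The second column of $E_v$ maps to $(0,1)$ modulo $\varepsilon$. So the class of $\kappa_\theta$ at $v$ can be computed in the same way from $\rho_v$. In particular, its $k$-component is unramified at each $v\mid p$.

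We claim that $\theta\mapsto\kappa_\theta$ is a bijection from $\Theta'$ onto the classes with this property. The first entry of $\kappa_\theta$ is the $\ft_1$-component of $\theta$. When that vanishes, the second entry is the $\ft_0$-component. This gives injectivity. Given a class $\kappa$ with this property, choose $\theta$ with $\ft_1$-component $\kappa_1$. Then $c\cup\kappa_1=0$, and at places with $q_v\equiv1$ this is \eqref{cup}. So $\theta\in\Theta'$, and $\kappa-\kappa_\theta$ comes from $\ft_0\otimes k$. The claim follows.

\emph{Step 3: the local conditions.} If $v\mid p$, then $\dot b_v$ is a non-zero multiple of the valuation of the first component of $\kappa_\theta$, and $\dot e_v$ is the value of the second component at $\phi_v$. So (S1) agrees with the table.

Let $v\nmid p$. The element $\tilde q_v$ has derivative zero: this follows from \eqref{qtilde} if $q_v\equiv\pm1$, and from $\det X_v=0$ otherwise. If $q_v\not\equiv1$, the local cocycle is
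\[\phi_v\mapsto(0,\dot e_v/2q_v),\qquad\sigma_v\mapsto(\dot b_v,\tfrac12c_v(c)\dot b_v).\]
So (S3) means $\dot e_v=0$, while (S2) and (S4) mean $\dot b_v=0$.

If $q_v\equiv1$, then $c$ and $\kappa_1$ are linearly dependent homomorphisms on $G_{F_v}$, by \eqref{cup}. Hence $\kappa_2'=\kappa_2-\frac12c\kappa_1$ is a homomorphism as well. From \eqref{Mid} we get $\dot\mu_v=\frac12\gamma_v(c)\dot\beta_v$. The values of $c$, $\kappa_1$, $\kappa_2'$ at the pair $(\sigma_v,\phi_v)$ are therefore
\[(c_v(c),\gamma_v(c)),\qquad(\dot b_v,\dot\beta_v),\qquad(-\dot a_v,\dot\delta_v).\]
For type $\ur$, (S2) means $\dot a_v=\dot b_v=0$. For type $\ps$, (S5) says that these three vectors lie on one line $u_v$. For type $\st^+$ with $c|_{G_{F_v}}\neq0$, the only possible $u_v$ is spanned by $(0,1)$. Then $K_{v,u}=\{b=\beta=0\}$, which is (S4). For type $\st^+$ with $c|_{G_{F_v}}=0$, every $u_v$ is possible, and the $K_{v,u}$ cover the quadric, which is (S5).

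This gives the bijection. The last assertion follows because $\Sel_\tau(tc)\simeq\Sel_\tau(c)$ for every $t\in k^\times$.
\end{proof}

\subsection{Connectedness}
We use the following theorem of Grothendieck \cite[Exp.~XIII, Th.~2.1]{Gr}. Let $B$ be a complete Noetherian local ring with irreducible spectrum, and let $\fa$ be a proper ideal generated by at most $\dim B-2$ elements. Then the punctured spectrum of $B/\fa$ is connected.

\begin{prop}\label{connected}
If $d-1+|T|+|W|\geq1$, then $\cX^*\setminus\{\fm\}$ is connected.
\end{prop}
\begin{proof}
\emph{Step 1: a model.} Let $\widetilde Z$ be the vector bundle over $(\PP^1_\cO)^W$ with fibres $Z_u$. It is smooth and irreducible, of relative dimension $h+2n_+$. Let $\widetilde Y$ be the $\cO$-scheme of tuples $(u,z,\ell,\mathcal B)$ in which $z\in Z_u$, $\mathcal B$ is an alternating $h\times h$ matrix, and $\ell$ is a line with
\[\varphi(z)\in\ell\subset K_u\cap L_{\mathcal B}.\]
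The projection to $(z,\mathcal B)$ is proper. Let $Y$ be its image, with the reduced structure. Then $\cX^*$ is the locus in $\Spec P$ where all $r_v$ vanish and $(\bz,\cA)\in Y$. Put $y_0=(0,\cA\bmod\fm)$.

\emph{Step 2: the geometric fibre of $\widetilde Y$ over $y_0$ is non-empty and connected.} Since $A\equiv0\pmod\fm$, the Lagrangian at $y_0$ is $\ker\bar\Lambda^t\oplus\operatorname{im}\bar\Lambda$. Let $N^0$ and $N^1$ be the subspaces of these two summands defined by the conditions $K_{v,u}$ for $v\notin W$. These conditions do not depend on $u$. Each place outside $T\cup W$ imposes one condition on $\bb$, so
\[\dim N^1\geq d-1+|T|+|W|\geq\max(1,|W|).\]
Sending a point to $\ell$ maps the fibre onto the subset $Q\subset\PP(N^0\oplus N^1)$ defined by $\ba_w\cdot\bb_w=0$ for $w\in W$. This map is proper, and its fibres are products of points and projective lines. So it suffices to show that $Q$ is connected.

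The set $Q$ contains $\PP(N^0)$ and $\PP(N^1)$. Each of its other points lies on a line in $Q$ meeting both. If $N^0=0$ we are done. Otherwise fix $0\neq\ba\in N^0$. The sum of the forms $\ba_w\cdot\bb_w$ vanishes on $N^0\oplus N^1$. So they impose at most $\max(0,|W|-1)$ conditions on $\bb\in N^1$, and there is a non-zero solution. This joins $\PP(N^0)$ to $\PP(N^1)$ inside $Q$.

\emph{Step 3: $\widetilde Y$ is normal and irreducible.} View $\varphi$ as a section of the rank $h$ bundle $K_u$ on $\widetilde Z$. At a place $w\in W$ of type $\st^+$, with $u_w=(u_1:u_2)$, we have
\[X=y\mat{-u_1u_2}{u_1^2}{-u_2^2}{u_1u_2},\qquad(b,-a)=yu_1\cdot(u_1,u_2)\]
for a fibre coordinate $y$. So one component of $\varphi$ at $w$ is $yu_1$. Apart from these, all components of $\varphi$ are distinct fibre coordinates. Thus $\varphi$ is a regular section with reduced zero scheme.

The scheme of triples $(u,z,\ell)$ with $\varphi(z)\in\ell\subset K_u$ is therefore the blow-up of $\widetilde Z$ along this zero scheme. It is irreducible. It is normal, since its exceptional divisor is a reduced Cartier divisor with regular complement. Now $\widetilde Y$ lies over the open subset where $\xi$ does not vanish on $\ell$. For $\xi\neq0$, the map $\mathcal B\mapsto\mathcal B\xi$ has image $\xi^\perp$, which contains $\eta$ because $\ell$ is isotropic. So $\widetilde Y$ is a bundle of affine spaces of dimension $\binom{h-1}2$ over that open subset. It is non-empty by Step 2, and the claim follows.

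The map $\widetilde Y\to Y$ is birational, since a general $z$ determines $u$ and $\ell$. Its base change to the completed local ring $\widehat\cO_{Y,y_0}$ has normal source, by excellence. This source is connected, by properness and Step 2. So it is irreducible, and hence $\Spec\widehat\cO_{Y,y_0}$ is irreducible. The ring $B=\widehat\cO_{Y,y_0}\widehat\otimes_\cO P$ is a power series ring over $\widehat\cO_{Y,y_0}$. So it has irreducible spectrum, and by \eqref{tangent}
\begin{equation}\label{dimB}
\dim B=1+(h+2n_+)+\binom{h-1}2+(h+n_++n_-).
\end{equation}

\emph{Step 4: counting equations.} Let $\fa\subset B$ be generated by the $r_v$ and by the entries of $\bz-z$ and $\cA-\mathcal B$. Then $\Spec B/\fa$ is homeomorphic to $\cX^*$. Let $\fa'\subset\fa$ be generated by:
\begin{itemize}
\item the $\binom h2$ entries of $\cA-\mathcal B$ above the diagonal;
\item the $h$ entries of $\bz-z$ belonging to $\xi$;
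\item the $n_-$ elements $r_v$ with $q_v\equiv-1$;
\item for each $v$ with $q_v\equiv1$, the entries of $\bz-z$ belonging to $c$, $\gamma$ and $\alpha$, with the last replaced by $r_v$ if $\tau_v=\ps$.
\end{itemize}
All entries of $\bz$ and $z$ lie in the maximal ideal $\fm_B$. So the values of a quadratic form at $\bz$ and at $z$ agree modulo $\fm_B\fa$. By (E1) and (E2), every local equation of weight $\leq0$ therefore lies in $\fa'+\fm_B\fa$. Hence so does each $\nu_i$. On $Y$ we have $\eta=\mathcal B\xi$. Comparing with \eqref{key2}, we see that the entries of $\bz-z$ belonging to $\eta$ lie in $\fa'+\fm_B\fa$. If $\tau_v=\ps$, so does the entry belonging to $\alpha$, because $\alpha=-\delta$ both on $Y$ and modulo $r_v$.

So $\fa=\fa'$ by Nakayama's lemma. This ideal has $\binom h2+h+n_-+3n_+$ generators, and by \eqref{dimB} this number is $\dim B-2$. Grothendieck's theorem finishes the proof.
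\end{proof}

\section{Proof of Theorem~\ref{thma}}\label{secA}
We use local-global compatibility for $\rho_f$ at all finite places (see \cite{Ca2} for $v\nmid p$, and \cite{Sk} and its references for $v\mid p$). We also use that the local components of a cusp form are generic. Thus, if the Weil--Deligne representation of $\rho_f$ at $v$ has unramified Weil action with Frobenius eigenvalues in the ratio $q_v$, its monodromy is non-zero.

\emph{Necessity.} Let $f$ have type $\tau$ and lift $\rhob_0$. For $v\mid p$, the representation $\rho_f|_{G_{F_v}}$ has an unramified quotient. This is clear for type $\st^+$. For type $\ur$ the representation comes from a $p$-divisible group. Since $F_v$ is unramified and $\rhob_0$ has an unramified constituent, this group has a non-zero \'etale quotient.

Choose a basis in which $\rho_f(g_0)=\mathrm{diag}(-1,1)$. As $\rho_f$ is irreducible, we can scale it so that $\rho_f$ has entries $\rho^f_{ij}$ in a $p$-adic ring of integers $\cO'\supset\cO$, and $\rho^f_{21}$ is non-zero modulo a uniformizer $\varpi$. Then $\varpi$ divides $\rho^f_{12}$. Consider
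\[\mat{\rho^f_{11}}{t'\rho^f_{12}/\varpi}{t\rho^f_{21}}{\rho^f_{22}}\quad\text{over the domain}\quad\cO'\llbracket t,t'\rrbracket/(tt'-\varpi).\]
This is conjugate to $\rho_f$ once $t$ is inverted, and it is an ordinary lift of $\rhob_0$. Let $\fp$ be the kernel of the resulting map from $P$.

We check that $\fp\in\cX$. If $v\mid p$, then $e_v=0$ for type $\st^+$. For type $\ur$, genericity gives $e_v\neq0$, so $b_v=0$. Now let $v\nmid p$. For type $\ur$ we have $X_v=0$. For type $\st^+$ with $q_v\not\equiv1$ we have $\tilde q_v=q_v$ and $\psi_v=1$, so $e_v=c_v=0$. For type $\st^+$ with $q_v\equiv1$, both $X_v$ and $M_v=\Phi_v-1$ have image in the stable line. For type $\st^-$ we have $\tilde q_v=q_v$ and $\psi_v=-q_v$, so $e'_v=b_v=0$. For type $\cu$ we have $r_v=0$ and $b_v\neq0$, so $e_v=0$. For type $\ps$ we have $r_v=0$, and the traceless matrix $M_v$ commutes with $X_v$, so it is a multiple of $X_v$.

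By \eqref{upper}, $\fp\in\cX^*$. Setting $t'=0$ gives a specialization of $\fp$ whose representation is $V_{tc}$ for some non-zero class $c$. It is ordinary and lower triangular, so $c$ is trivial above $p$. The equations of $\cX$ show that $c$ is unramified outside $U$. So $c\in C_\tau$ and $\fp_c\in\cX^*$. Proposition~\ref{selmer} gives $\Sel_\tau(c)\neq\{0\}$.

\emph{Sufficiency.} Here we need the following result.

\begin{thm}[{Skinner--Wiles \cite[Theorem A]{SW}, Pan \cite[Theorem 5.1.2]{P}}]\label{swp}
Let $F$ be a totally real abelian field in which the odd prime $p$ is unramified.
\begin{enumerate}
\item The closed $\cO$-subalgebra of $R$ generated by the traces of $\rho$ is finite over $\cO$.
\item Let $\rho':G\to\GL_2(\overline{\QQ}_p)$ be irreducible, with determinant $\chi_p$ and semi-simplified reduction $\rhob_0$. If $\rho'$ has an unramified quotient at each $v\mid p$, then it comes from a cuspidal Hilbert newform of parallel weight $2$ and trivial character.
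\end{enumerate}
\end{thm}

To be precise about (1), Pan considers the pseudo-deformations of $\rhob_0$ with determinant $\chi_p$ which are reducible at each $v\mid p$. He proves that their universal ring is finite over the Iwasawa algebra parametrizing the restrictions to inertia of the local characters lifting $1$. Over $R$ those restrictions are trivial.

Suppose $\Sel_\tau(c)\neq\{0\}$ but $\tau$ does not occur. Let $\cX^+\subset\cX$ be the locus where $\rho_{21}=0$, and let $\cX^-\subset\cX$ be the locus where $\rho_{12}=0$ and $p=0$.

\begin{lem}\label{twopieces}
We have $\cX=\cX^+\cup\cX^-$ and $\cX^+\cap\cX^-=\{\fm\}$.
\end{lem}
\begin{proof}
Let $\fp\in\cX$, and work over $P/\fp$. Suppose first that $\rho_{12}(g)\rho_{21}(g')\neq0$ for some $g,g'$. This element equals $\rho_{11}(gg')-\rho_{11}(g)\rho_{11}(g')$, and $2\rho_{11}(g)=\tr\rho(g)-\tr\rho(g_0g)$. So it is a non-zero non-unit in the ring of traces. By Theorem~\ref{swp}(1), $p\notin\fp$. The ring $(P/\fp)[1/p]$ is Jacobson. So some $\overline{\ZZ}_p$-point of $\cX$ carries an irreducible representation, which is $\rho_f$ for a newform $f$ by Theorem~\ref{swp}(2).

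This $f$ has type $\tau$. At places of type $\ps$ or $\cu$, and at places $v\nmid p$ of type $\ur$, this is immediate. At places of type $\st^\pm$, the equations of $\cX$ show that the semi-simplification of $\rho_f|_{G_{F_v}}$ is $\psi\chi_p\oplus\psi$, with $\psi$ unramified and $\psi(\phi_v)=\pm1$. Genericity then gives the type. At $v\mid p$ of type $\ur$ we have $b_v=0$. So either $\psi_v^2\neq1$, or $\psi_v=1$ and the extension class is the Kummer class of a unit. In both cases $\rho_f$ is crystalline at $v$. This contradicts the assumption that $\tau$ does not occur.

So $\rho$ is triangular at every $\fp\in\cX$. The character $\rho_{22}$ is unramified above $p$ and lifts $1$, so it has finite $p$-power order. In characteristic $p$ it is therefore trivial. This proves $\cX^+\cap\cX^-=\{\fm\}$.

It remains to exclude the case $\rho_{12}=0$, $\rho_{21}\neq0$ and $p\notin\fp$. Passing to a $\overline{\ZZ}_p$-point, we would get a non-zero class in $H^1(G,E(\rho_{22}^2\chi_p^{-1}))$ which is trivial above $p$, for some $p$-adic field $E$. The local $H^1$ vanishes at all $v\nmid p$. So Poitou--Tate duality would give $H^2(G,E(\rho_{22}^{-2}\chi_p^2))\neq0$. But this group vanishes, because $K_2$ of a ring of $S$-integers of a number field is finite \cite{Ga,Ta}.
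\end{proof}

If $F=\QQ$ and $T=W=\emptyset$, then $\Sel_\tau(c)=0$. Indeed, $\kappa_1$ is then a Kummer class all of whose valuations vanish, so it is zero, and $\kappa_2$ is an everywhere unramified character. Hence $d-1+|T|+|W|\geq1$, and Proposition~\ref{connected} applies.

This inequality also shows that some $(T\cup W)$-unit of $F$ is not a $p$-th power. Let $\kappa_1$ be its Kummer cocycle, normalized to vanish at $g_0$. The lift $\left(\begin{smallmatrix}\omega_p&t\kappa_1\\0&1\end{smallmatrix}\right)$ over $\FF_p\llbracket t\rrbracket$ kills all non-units of weight $\leq0$, and it kills $b_v$ for $v\notin T\cup W$. So it gives a point of $\cX^+\setminus\{\fm\}$, which lies in $\cX^*$ by \eqref{upper}. By Proposition~\ref{selmer}, $\cX^*$ also contains the point $\fp_c\in\cX^-\setminus\{\fm\}$.

By Lemma~\ref{twopieces}, $\cX^*\setminus\{\fm\}$ is disconnected. This contradicts Proposition~\ref{connected}, and proves the theorem.

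\section{Proof of Theorem~\ref{thmb}}\label{secB}
Fix a non-zero $c\in C_\tau$. Let $K^1$ be a subspace of the space $k^h$ of vectors $\bb$, let $K^0$ be its annihilator in the space of vectors $\ba$, and put $K=K^0\oplus K^1$. Define
\[S^1=\ker(\bar\Lambda:k^n\to k^h/K^1),\qquad S^0=K^0\cap\ker\bar\Lambda^t.\]
The space $S^0$ is dual to the cokernel of the map defining $S^1$. So
\begin{equation}\label{index}
\dim S^1-\dim S^0=n-\operatorname{codim}K^1.
\end{equation}
Also $\bar\Lambda^tK^0$ is the annihilator of $S^1$. The description of $L(c)$ therefore gives an exact sequence
\begin{equation}\label{exact}
0\to S^0\to L(c)\cap K\to\operatorname{rad}\big(A(c)|_{S^1}\big)\to0.
\end{equation}
As $A(c)$ is alternating, $\dim(L(c)\cap K)$ has the same parity as \eqref{index}.

\begin{lem}\label{locallytrivial}
If $c$ is trivial at some $w\in W$, then $\Sel_\tau(c)\neq\{0\}$.
\end{lem}
\begin{proof}
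Choose $u$ with $\bz(c)\in Z_u$, taking $u_v=(0:1)$ at all places of $W$ of type $\st^+$. Then $K_u$ has the form $K^0\oplus K^1$. Replace its factor at $w$ by $\{b=\beta=0\}$ or by $\{a=b=0\}$. For one of these two choices \eqref{index} is odd, so the intersection with $L(c)$ contains a non-zero vector. Its component at $w$ is isotropic, so the vector lies in $K_u$ after a change of $u_w$. This change is permitted, because $\bz_w(c)=0$. Now apply Proposition~\ref{selmer}.
\end{proof}

Suppose instead that $c$ is non-trivial at every $w\in W$. Then there is exactly one $u$ with $\bz(c)\in Z_u$. It has $u_w=(0:1)$ at places of type $\st^+$, and $u_w=(c_w(c):\gamma_w(c))$ at places of type $\ps$. Write $K_u=K^0_c\oplus K^1_c$, and let $S^0_c$ and $S^1_c$ be the associated spaces. A place contributes $0$ to $\operatorname{codim}K^1_c$ if it lies in $T$. It contributes $2$ if it lies in $W$ and has type $\st^+$, and it contributes $1$ otherwise. So \eqref{index} equals $\Delta_\tau$. By \eqref{exact} and Proposition~\ref{selmer},
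\begin{equation}\label{vanish}
\Sel_\tau(c)=0\iff S_c^0=0\text{ and $A(c)$ is non-degenerate on }S^1_c.
\end{equation}
When this holds, $\Delta_\tau=\dim S^1_c$ is even and non-negative. Together with Theorem~\ref{thma} and Lemma~\ref{locallytrivial}, this proves Theorem~\ref{thmb} if $\dim C_\tau\leq1$.

Now let $\dim C_\tau\geq2$, and suppose that $\tau$ does not occur. By Lemma~\ref{locallytrivial}, $C_\tau$ injects into $H^1(F_w,k(-1))$ for all $w\in W$. So both sides of \eqref{vanish} hold for every $c\neq0$. Let $c$ vary on a line in $\PP(C_\tau)$, and let $n_{\ps}$ be the number of places of type $\ps$. The spaces $k^h/K_c^1$ form a vector bundle of degree $n_\ps$ on this line. Since $S_c^0=0$, the trivial bundle $k^n$ surjects onto it. The kernel $\mathcal S$ has fibres $S_c^1$, rank $\Delta_\tau$ and degree $-n_\ps$.

The forms $A(c)$ are linear in $c$ and non-degenerate on the fibres of $\mathcal S$. So they give an isomorphism $\mathcal S(-1)\simeq\mathcal S^\vee$. Comparing degrees, we get $\Delta_\tau+2n_\ps=0$. Hence $\Delta_\tau=n_\ps=0$.

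When $n_\ps=0$, Proposition~\ref{selmer} identifies $S_c^0$ with the space of homomorphisms $G_F\to k$ which are unramified outside $W$ and trivial at $T$. So all the conditions in (3) hold. Conversely, if they hold, then $S_c^0=0$ and $\dim S_c^1=\Delta_\tau=0$ for every $c\neq0$. Thus every $\Sel_\tau(c)$ vanishes, and $\tau$ does not occur.

Finally, assume (3). If $W=\emptyset$, then $\Delta_\tau=0$ forces $d=1$ and $T=\emptyset$. If there is a place $w\in W$, then $H^1(F_w,k(-1))$ has dimension $2$, so $\dim C_\tau=2$. By \S\ref{secC} we get $|W|\leq|U|\leq2$, and so $d=1+|W|-|T|\leq3$. This completes the proof.

\section{Proofs of Corollaries}\label{seccor}

\begin{proof}[Proof of Corollary~\ref{cora}]
Choose a type of level $\fn$ with $\tau_v=\st^-$ wherever this is possible. Then $\dim C_\tau\geq|U|=t(\fn)$. By Theorem~\ref{thmb}, $\tau$ occurs unless $F=\QQ$ and all primes dividing $\fn$ have type $\st^-$. In that case change one of them to $\st^+$. The new type has $\Delta_\tau=1$ and $C_\tau\neq0$, so it occurs.
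\end{proof}

For $F=\QQ$, the last two conditions in Theorem~\ref{thmb}(3) are explicit. The class $c_w$ is ramified at $w$, and the other basis elements of $C_\tau$ are not. So if $U=\{w,\ell\}$, injectivity at $w$ means that $c_\ell$ is non-trivial at $w$. If $|T|=|W|$, the condition on cyclic extensions means that $(\log_w\ell)_{w\in W,\ell\in T}$ is invertible.

\begin{proof}[Proof of Corollary~\ref{corb}]
By Corollary~\ref{cora} we may assume $t(N)=2$. Suppose some prime $q\equiv-1\pmod p$ divides $N$ exactly once. Choose the type at the other prime $\equiv\pm1$ so that it lies in $U$. The two signs at $q$ then give types with $C_\tau\neq0$ and with $\Delta_\tau$ of opposite parities. So $N$ occurs.

Otherwise $\tau$ is determined by $N$ up to the roots of unity $\zeta_v$, and $\dim C_\tau=2$. Theorem~\ref{thmb}(3) requires that no prime has type $\ps$ and that $|T|=|W|$. This leaves $N=wq^2$ and $N=w_1w_2\ell_1\ell_2$, with the stated conditions.
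\end{proof}

\begin{proof}[Proof of Corollary~\ref{corc}]
Here $\dim C_\tau=m+r$ and $\Delta_\tau=s-2m$. If $s=0$, then $T=W=\emptyset$, and we saw in \S\ref{secA} that every $\Sel_\tau(c)$ vanishes. Let $s\geq1$. If $m+r=1$ and $s$ is even, then $\Delta_\tau$ is even and non-negative, so case (2) of Theorem~\ref{thmb} is condition (1). Case (3) requires $s=2m$ and $m+r=2$, which gives condition (2).
\end{proof}

\begin{thebibliography}{WWE}
\bibitem[BC]{BC} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BM]{BM} N. Billerey, R. Menares, \emph{On the modularity of reducible mod $l$ Galois representations}, Math. Res. Lett. 23 (2016).
\bibitem[Bo]{Bo} G. B\"ockle, \emph{A local-to-global principle for deformations of Galois representations}, J. Reine Angew. Math. 509 (1999).
\bibitem[Ca1]{Ca} H. Carayol, \emph{Sur les repr\'esentations galoisiennes modulo $\ell$ attach\'ees aux formes modulaires}, Duke Math. J. 59 (1989).
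\bibitem[Ca2]{Ca2} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[D]{D} S. V. Deo, \emph{Non-optimal levels of some reducible mod $p$ modular representations}, arXiv preprint (2022).
\bibitem[DT]{DT} F. Diamond, R. Taylor, \emph{Non-optimal levels of mod $l$ modular representations}, Invent. Math. 115 (1994).
\bibitem[DoT]{DoT} A. Dotto, J. A. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[FR]{FR} D. Fretwell, J. Roberts, \emph{Hilbert modular Eisenstein congruences of local origin}, arXiv:2411.06987.
\bibitem[Ga]{Ga} H. Garland, \emph{A finiteness theorem for $K_2$ of a number field}, Ann. of Math. 94 (1971).
\bibitem[Gr]{Gr} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux} (SGA 2), North-Holland (1968).
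\bibitem[HU]{HU} C. Huneke, B. Ulrich, \emph{Divisor class groups and deformations}, Amer. J. Math. 107 (1985).
\bibitem[KL]{KL} Y.-H. Kiem, J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).
\bibitem[LPW]{LPW} J. Lang, R. Pollack, P. Wake, \emph{Counting level-raising congruences using modular representation theory}, arXiv:2609.05144.
\bibitem[LW]{LW} J. Lang, P. Wake, \emph{A modular construction of unramified $p$-extensions of $\QQ(N^{1/p})$}, Proc. Amer. Math. Soc. Ser. B 9 (2022).
\bibitem[Ma]{Ma} K. Martin, \emph{The Jacquet--Langlands correspondence, Eisenstein congruences, and integral $L$-values in weight 2}, Math. Res. Lett. 24 (2017).
\bibitem[M]{M} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer (2008).
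\bibitem[P]{P} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022); arXiv:1901.07166.
\bibitem[PR]{PR} B. Poonen, E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012).
\bibitem[Sk]{Sk} C. Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).
\bibitem[SW]{SW} C. Skinner, A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem[Ta]{Ta} J. Tate, \emph{Relations between $K_2$ and Galois cohomology}, Invent. Math. 36 (1976).
\bibitem[WWE]{WWE} P. Wake, C. Wang-Erickson, \emph{The Eisenstein ideal with squarefree level}, Adv. Math. 380 (2021).
\bibitem[WE]{WE} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).
\bibitem[Wi]{Wi} A. Wiles, \emph{The Iwasawa conjecture for totally real fields}, Ann. of Math. 131 (1990).
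\bibitem[Y]{Y} H. Yoo, \emph{Non-optimal levels of a reducible mod $\ell$ modular representation}, Trans. Amer. Math. Soc. 371 (2019).
\end{thebibliography}

\end{document}
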